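# A hitting-time sandwich theorem for random regular and biregular graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We couple a uniformly random regular graph, or a uniformly random biregular bipartite graph with arbitrary part sizes, with the random graph process. With high probability it contains every graph of the process whose degrees are at most its own, and is contained in every graph of the process whose degrees are at least its own. The only assumption is that the degrees of the graph and of its complement grow faster than $\log n$. In that range this proves two conjectures of Klimošová, Reiher, Ruciński and Šileikis, and the hitting-time conjecture of Behague, Il'kovič and Montgomery.

## 1. Introduction

The *host* $K$ is either $K_n$, or $K_{n_1,n_2}$ with $n=n_1\ge n_2$. Its *classes* are $V_1,V_2$, where $|V_1|=n$. For $K_n$, both classes are the whole vertex set. Let $\Gamma(v)$ be the neighbourhood of $v$ in $K$, and put $M_v=|\Gamma(v)|$ and $M=\min_vM_v$.

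Let $0<p<1$ and $q=1-p$. Let $R$ be a uniformly random spanning subgraph of $K$ in which each $v$ has degree $pM_v$; we assume that one exists. Call the edges of $K$ *pairs*. Give the pairs independent uniform *labels* $U_e\in[0,1]$, and let $G_t=\{e:U_e\le t\}$. Then $G_t$ is the binomial random subgraph of $K$, and $(G_t)$ is the random graph process.

### Previous results

For $K=K_n$ and $pn\gg\log n$, Kim and Vu [8] conjectured that there is a coupling with $G_{(1-o(1))p}\subseteq R\subseteq G_{(1+o(1))p}$ with high probability (whp). After progress in [8, 2, 3, 9], Gao, Isaev and McKay [4] proved this for $pqn\gg\log^4n$; see also [5]. Behague, Il'kovič and Montgomery [1] proved it in full, with densities $(1\pm\varepsilon)p$ whenever $pn\ge C(\varepsilon)\log n$.

For bipartite hosts, the best result I know is Theorem 2 of Klimošová, Reiher, Ruciński and Šileikis [9]. It assumes $q\ge C(\log n/n_2)^{1/4}$ and gives $G_{(1-2\gamma)p}\subseteq R$ with polynomially small failure probability. The error satisfies

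- $\gamma\asymp p^2\mathbb I+\sqrt{\log n/(pn_2)}$ for $p\le0.49$;
- $\gamma\gtrsim q^{3/2}\mathbb I+(\log n/n_2)^{1/4}$ for $p>0.49$.

Here $\mathbb I$ is an indicator which equals $1$, in particular, when $n_1/n_2\gg\log n$. For $n_1=n_2$, they obtain $R\subseteq G_{(1+o(1))p}$ when $p\gg(\log^3n/n)^{1/4}$.

Conjectures 1 and 2 of [9], one for each kind of host, say that degrees are the only obstruction: if whp every degree of $G_{p'}$ is at most the corresponding degree of $R$, then $G_{p'}\subseteq R$ whp under some coupling. For $K_n$, Conjecture 1.3 of [1] is a stronger, hitting-time version.

### New results

**Theorem 1.** Suppose $pqM/\log n\to\infty$. There is a coupling of $R$ with the labels such that whp, for all $t$ simultaneously:

- if $\deg_{G_t}(v)\le pM_v$ for all $v$, then $G_t\subseteq R$;
- if $\deg_{G_t}(v)\ge pM_v$ for all $v$, then $R\subseteq G_t$.

Both conditions are clearly necessary. Theorem 1 proves all three conjectures when $pqM\gg\log n$. It also determines the sharp width of the sandwich. Put
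$$\eta=\sqrt{2pq\log n/M}.$$
By the degree estimates in Section 4.1, for fixed $\varepsilon>0$ we have $G_{p-(1+\varepsilon)\eta}\subseteq R\subseteq G_{p+(1+\varepsilon)\eta}$ whp, and neither inclusion can hold whp with $1-\varepsilon$ in place of $1+\varepsilon$.

We also prove a version with polynomial failure probability.

**Theorem 2.** For every $A>0$ there are $C_0,C$ such that the following holds. If $pqM\ge C_0\log n$ and $s=C\sqrt{pq\log n/M}$, then there is a coupling with
$$\mathbb P(G_{p-s}\subseteq R\subseteq G_{p+s})\ge1-n^{-A}.$$

So in [9, Theorem 2] one can take $\gamma=O(\sqrt{q\log n/(pn_2)})$ for all part sizes, assuming only $pqn_2\ge C_0\log n$. The three conjectures also cover $pqM=O(\log n)$, and I do not settle them there.

### Method

Section 3 couples uniform graphs with two nearby degree sequences. It reveals edges in random order, as in [8, 2, 3, 9], and uses switchings [11] whose counts need only be accurate for most completions, as in [9, 1]. The last edges, which obstruct the upper inclusion, are placed by a stationary Markov chain. Section 4 first matches the neighbourhoods of the vertices of atypical degree, one at a time, and then applies Section 3 to the rest. Comparing degree sequences by moving one edge (Lemma 3) is the degree switching used by Liebenau and Wormald [10]. The only results quoted without proof are standard probability estimates.

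## 2. Tools

Taking complements and replacing $U_e$ by $1-U_e$ exchanges $p$ and $q$, so **we assume $p\le1/2$**. Put
$$\ell=\log n,\qquad d=pM,\qquad\rho=\sqrt{\ell/d}.$$
We always assume that $\rho$ is below a small constant. In particular $n$ and $d$ are large.

An event holds *with very high probability* (wvhp) if it fails with probability at most $n^{-A'}$, where the constant $A'$ can be chosen as large as we wish. Implicit constants and the bound on $\rho$ may depend on this choice. We freely take union bounds over polynomially many such events. By Markov's inequality, if an event holds wvhp, then wvhp its conditional failure probability given a fixed $\sigma$-field is at most $n^{-10}$.

We also use Chernoff bounds in their martingale form. Let $X$ be a sum of adapted indicators and let $\mu$ be the sum of their conditional probabilities. Then wvhp $X\le2\mu+O(\ell)$ and $\mu\le2X+O(\ell)$. If $\mu\le m$ surely, then wvhp $|X-\mu|=O(\sqrt{m\ell}+\ell)$.

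A degree sequence $D$ is *$\beta$-regular* if $|D_v-pM_v|\le\beta pM_v$ for all $v$; here $pM_v$ need not be an integer. Let $Z(D)$ count the subgraphs of $K$ with degrees $D$. When $Z(D)>0$, let $\mu_D$ be the uniform law on them. After vertices are deleted, these notions refer to the smaller host.

The *row* of $u$ is its neighbourhood $N(u)$. Under $\mu_D$, given the row of $u$, the graph $G-u$ is uniform with its degree sequence.

### 2.1 Moving one unit of degree

**Lemma 3.** Let $v\ne w$ lie in the same class, and let $D'=D-\mathbf 1_v+\mathbf 1_w$.

(a) If $D_v>D_w$, then $Z(D')\ge \dfrac{D_v}{D_w+1}Z(D)$.

(b) If $D$ is $10^{-3}$-regular, then $Z(D')\ge\Big(1-30\dfrac{|D_v-D_w|+1}{pM_v}\Big)Z(D)$.

*Proof.* Assume $Z(D)>0$. For a graph with degrees $D$, put
$$a=|N(v)\setminus(N(w)\cup\{w\})|,\qquad b=|N(w)\setminus(N(v)\cup\{v\})|.$$
There are $a$ ways to replace an edge $vz$ by a new edge $wz$, and each resulting graph arises in $b+1$ ways. Hence
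$$\frac{Z(D')}{Z(D)}\ge\mathbb E_{\mu_D}\frac a{b+1}=\mathbb E_{\mu_D}\Big[1+\frac{D_v-D_w-1}{b+1}\Big].$$
Since $b\le D_w$, this gives (a).

For (b), put $x=pM_v$. It suffices to show that $|N(v)\cap N(w)|<0.95x$ with probability $1-e^{-\Omega(x)}$, because then $b\ge x/25$.

Consider a graph in which this codegree is $c\ge0.9x$. Let $I$ and $O$ consist of the vertices of $\Gamma(v)\setminus\{w\}$ adjacent to both, and to neither, of $v,w$. Then $|I|+|O|\ge0.89M_v$ and $|O|\ge0.77x$. Choose $y\in I$, $y'\in O$ and $z\in N(y')\setminus(N(y)\cup\{y\})$. Replacing $vy,y'z$ by $vy',yz$ lowers the codegree by one.

To count these choices, put $x'=pM_y$. Let $\alpha_z$ and $\omega_z$ be the proportions of $I$ and of $O$ adjacent to $z$. Then $\min(\alpha_z,\omega_z)\le0.501/0.89<3/5$, so $\alpha_z\omega_z\le\frac38(\alpha_z+\omega_z)$. The average of $|N(y)\cap N(y')|$ over $I\times O$ is therefore
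$$\sum_z\alpha_z\omega_z\le\tfrac38\cdot2.002\,x'.$$
So there are at least $|I||O|x'/5\ge x^2x'/10$ switchings. A graph with codegree $c-1$ admits at most $(0.102x)^2\cdot1.001x'\le x^2x'/20$ inverse switchings. Thus $\mathbb P(\text{codegree}=c)\le\frac12\mathbb P(\text{codegree}=c-1)$ for $c\ge0.9x$, as required. ∎

### 2.2 Balanced sets

A random $j$-subset $S$ of a finite set $\Omega$ is *$\gamma$-balanced* if any two $j$-sets that differ by one exchange have probabilities within a factor $e^\gamma$. This property survives mixing laws with the same $j$. It also holds for $S\setminus P$ in $\Omega\setminus P$, conditionally on $S\cap P$. With $\pi=j/|\Omega|$, exchanging two elements and averaging gives
$$e^{-\gamma}\le\frac{\mathbb P(x\in S)}{\pi}\le e^\gamma,\qquad e^{-\gamma}\le\frac{\mathbb P(x\notin S)}{1-\pi}\le e^\gamma.\tag{1}$$

Under $\mu_D$, the probability of a row is proportional to the number of its completions on $K-u$. So Lemma 3(b) gives the following.

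**Row estimate.** Suppose $D$ is $10^{-4}$-regular and its values on $\Gamma(u)$ differ by at most $\Delta$. Then the row of $u$ is $O((\Delta+1)/(pM_w))$-balanced, where $w\in\Gamma(u)$. In particular, it is $O(\beta+1/d)$-balanced if $D$ is also $\beta$-regular.

**Lemma 4.** Let $S$ be a $\gamma$-balanced $j$-subset of $\Omega$, where $\gamma\le1$, and let $\pi=j/|\Omega|$ and $P\subseteq\Omega$.

(a) For real $\lambda$, $\ \mathbb Ee^{\lambda|S\cap P|}\le\exp\big(e^{\pm\gamma}\pi|P|(e^\lambda-1)\big)$, where the sign is that of $\lambda$.

(b) If $S_0$ is a uniform $j$-subset, then $d_{TV}(S\cap P,S_0\cap P)=O(\gamma\sqrt{\pi|P|})$.

(c) Let $\sigma$ list $S$ in uniformly random order, followed by $\Omega\setminus S$ in uniformly random order. Let $S'$ be a $\gamma$-balanced $j'$-subset with $j'\le0.6|\Omega|$. For some $r=O(\gamma j'+\ell)$, we can couple $\sigma$ and $S'$ so that wvhp $S'$ contains the first $j'-r$ elements of $\sigma$ and lies within its first $j'+r$ elements.

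*Proof.* (a) Repeated use of (1) gives
$$\mathbb P(J\subseteq S)\le(e^\gamma\pi)^{|J|},\qquad\mathbb P(J\cap S=\emptyset)\le(1-e^{-\gamma}\pi)^{|J|}.$$
For $\lambda\ge0$, expand $\prod_{x\in P}(1+(e^\lambda-1)1_{x\in S})$. For $\lambda<0$, expand $\prod_{x\in P}(e^\lambda+(1-e^\lambda)1_{x\notin S})$.

(b) Reveal the elements of $P$ one at a time. By (1), the conditional inclusion probabilities $a$ for $S$ and $a_0$ for $S_0$ satisfy $|a-a_0|=O(\gamma\min(a_0,1-a_0))$. The relative entropy of this step is at most $(a-a_0)^2/(a_0(1-a_0))=O(\gamma^2a)$. The total is $O(\gamma^2\mathbb E|S\cap P|)$. Apply Pinsker's inequality.

(c) Define $\sigma'$ from $S'$ in the same way. In either ordering, given an initial segment, the probabilities of the remaining elements to come next are within a factor $e^\gamma$ of each other.

Give the elements independent $\mathrm{Exp}(1)$ clocks $E_x$, and use the same clocks for both orderings. To generate an ordering, run the remaining clocks down at speeds in $[1,e^\gamma]$ proportional to these probabilities, and append an element when its clock expires. Memorylessness shows that each ordering has the correct law.

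Element $x$ appears at a time in $[e^{-\gamma}E_x,E_x]$. Write $E_{(i)}$ for the order statistics. The first $i$ elements of either ordering all have $E_x\le e^\gamma E_{(i)}$, and they include every $x$ with $E_x<e^{-\gamma}E_{(i)}$. So it suffices to have $E_{(i+r)}>e^{2\gamma}E_{(i)}$ for $i=j'-r$ and $i=j'$; an index out of range makes the corresponding claim trivial.

The spacings $E_{(i+1)}-E_{(i)}$ are independent exponentials of rates $|\Omega|-i$. Hence wvhp $E_{(j')}=O((j'+\ell)/|\Omega|)$ and $E_{(i+r)}-E_{(i)}\ge r/(2|\Omega|)$, provided $r$ is at least a large multiple of $\ell$. The claim follows. ∎

Let $e_G(Y,W)$ count the ordered pairs $(y,w)\in Y\times W$ with $yw\in G$.

**Lemma 5.** Let $G\sim\mu_D$, where $D$ is $\beta$-regular and $\rho^2\le\beta\le10^{-5}$. Let $Y,W$ be fixed sets, lying in opposite classes if $K$ is bipartite. Then wvhp
$$e_G(Y,W)=p|Y||W|+O\Big((|Y|+\ell)\big(\beta p|W|+\sqrt{p|W|}+\ell\big)\Big).$$

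*Proof.* Split $Y$ into $O(|Y|/\ell+1)$ groups of at most $\ell$ vertices. Treat each group $Y'$ separately, revealing its rows one at a time. Since $\ell/d\le\beta$, the remaining degree sequence stays $O(\beta)$-regular. By Lemma 4(a), Chernoff's argument applies to $e_G(Y',W\setminus Y')$ with success probabilities $p(1+O(\beta))$. Pairs inside $Y'$ contribute $O(\ell^2)$. So wvhp
$$e_G(Y',W)=p|Y'||W|+O\big(\ell\beta p|W|+\ell\sqrt{p|W|}+\ell^2\big).$$
Sum over the groups. ∎

### 2.3 Dominating adaptive choices

**Lemma 6.** Consider a finite random process in which each step selects at most one element of a set of size at most $2n^2$. Suppose step $i$ selects $x$ with conditional probability $\pi_i(x)\le b_x$, where $b_x$ is deterministic. The process can be realised together with independent $\mathrm{Exp}(1)$ variables $E_x$, independent of its initial state, so that wvhp every selected $x$ satisfies
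$$E_x\le2\sum_i\pi_i(x)+O(\ell b_x).$$

*Proof.* Give each element, and the option "no selection", an independent Poisson process of rate one. In step $i$, advance these processes at speeds equal to their selection probabilities until a point is met, and select its owner. Sample the rest of the step from its conditional law. This gives the correct law, and the duration $\zeta_i$ of the step is $\mathrm{Exp}(1)$ given the past.

Let $E_x$ be the first point of the process of $x$. If $x$ is ever selected, then $E_x\le\sum_i\pi_i(x)\zeta_i$. For $\pi\le b$ we have $\mathbb Ee^{\pi\zeta_i/(2b)}\le e^{\pi/b}$. Therefore $\exp\big(\sum_i\pi_i(x)(\zeta_i-2)/(2b_x)\big)$ has expectation at most one, and Markov's inequality finishes the proof. ∎

## 3. Comparing two degree sequences

**Proposition 7.** Fix $A,L\ge1$. There are $c\in(0,1)$ and $C$ such that the following holds for sufficiently small $\rho$. Let $D,D'$ be realisable $\beta$-regular sequences, where
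$$d^{-1/2}+\rho^2\le\beta\le L\rho.$$
Let $G\sim\mu_D$. Give its edges independent uniform labels in $[0,p]$, and the other pairs independent uniform labels in $(p,1]$. This labelled graph can be coupled with $G'\sim\mu_{D'}$ so that, with probability at least $1-n^{-A}$, every pair of $G\triangle G'$ has its label within $Cp\beta^c\rho^{1-c}$ of $p$.

*Proof of Theorem 2.* Condition on the degree sequence $D$ of $G_p$. Wvhp it is $L\rho$-regular for a constant $L\ge2$. In that case apply Proposition 7 with exponent $A+1$, $\beta=L\rho$ and $D'_v=pM_v$. Otherwise sample $R$ independently. Finally, $p\rho\le\sqrt{2pq\ell/M}$. ∎

The rest of this section proves Proposition 7.

### 3.1 Revealing edges in random order

Give the edges of $G$ independent uniform *times* $t_e\in[0,1]$. The labels will be assigned only at the end. Put
$$X_\tau=\{e\in G:t_e\le\tau\},\qquad F_\tau=G\setminus X_\tau,$$
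and let $\tau$ decrease from $1$. Given the history of $F$ so far, $G$ is uniform among the graphs with degrees $D$ that contain $F_\tau$. So $F$ is a Markov process, in which a pair $e\notin F_\tau$ is added at rate
$$\lambda_e=\mathbb P(e\in G\mid F_\tau)/\tau.$$
Define $h_v$ and $y_v$ by $h_v=D_v-\deg_{F_\tau}(v)=\tau pM_v(1+y_v)$. Put
$$\tau_1=C_1\rho^2,\qquad\xi=\xi(\tau)=\min(\beta/\tau,\ \rho/\sqrt\tau),$$
where $C_1$ is a large constant.

**Lemma 8.** Wvhp, for all $\tau\in[\tau_1,1]$, every vertex has $y_v=O(\rho/\sqrt\tau)$, and every pair $uv\notin F_\tau$ satisfies
$$\lambda_{uv}=\frac{p\psi}{q+\tau p\psi},\qquad\text{where }\psi=(1+y_u)(1+y_v)(1+O(\xi)).$$
The implicit constants do not depend on $C_1$.

*Proof.* First fix $\tau$. The bound on $y_v$ is Chernoff's inequality. Our assumptions give
$$\beta+(\tau d)^{-1/2}+\ell/(\tau d)=O(\xi).$$
Write $X=X_\tau$ and $W_u=\Gamma(u)\setminus N_G(u)$.

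If $uv\in X$, choose $ab\in X$ with $a\in W_u$ and $b\in W_v$, and replace $uv,ab$ by $ua,vb$. This preserves the degrees and keeps all edges of $F_\tau$. The number of choices is
$$f=e_X(W_u,W_v).$$
If $uv\notin G$, the number of inverse switchings is
$$g=h_uh_v-e_G(N_X(u),N_X(v))-|N_X(u)\cap N_X(v)|.$$

Condition on the rows of $u,v$ and on the times of their edges. In each case the two relevant sets are now fixed and avoid $u,v$, so Lemma 5 applies on $K-u-v$. In the first case it gives, wvhp,
$$e_G(W_u,W_v)=(1+O(\beta))pq^2M_uM_v\qquad(uv\in G).\tag{2}$$
Passing from $G$ to $X$ multiplies this by $\tau$, with relative error $O(\sqrt{\ell/(\tau dM)})=O(\xi)$ by Chernoff's inequality. In the second case, $h_u,h_v\ge\tau d/2\ge\ell$. So wvhp, in the respective cases,
$$f=(1+O(\xi))\tau pq^2M_uM_v,\qquad g=(1+O(\xi))qh_uh_v.\tag{3}$$

Wvhp $F_\tau$ is such that (3) fails for at most an $n^{-10}$ proportion of its completions. These exceptions are negligible, since $f,g\le n^2$ and $\xi\ge n^{-1/2}$. Counting the switchings in two ways gives
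$$\frac{\mathbb P(uv\in G\mid F_\tau)}{\mathbb P(uv\notin G\mid F_\tau)}=\frac{\tau p}q(1+y_u)(1+y_v)(1+O(\xi)),$$
which is the required formula.

Finally, take a union bound over a grid of values of $\tau$ whose spacing is a large negative power of $n$. Wvhp any two edge times are more than two spacings apart. Then each state of $F$ also occurs at a nearby grid point. ∎

We take $C_1$ large enough that $\psi\in[1/2,2]$ in Lemma 8. Then $\lambda_e\ge p/3$.

### 3.2 Running two processes together

Let $F'$ be the corresponding process for $D'$, with quantities $\lambda'_e$ and $y'_v$. We couple $F$ and $F'$ on $[\tau_1,1]$. For each pair $e$, take an independent uniform $\omega_e\in[0,1]$ and an independent unit-intensity Poisson process $\Pi_e$ on $[0,1]\times[0,\infty)$. Put $\lambda_e=0$ for $e\in F$. A pair $e\notin F'$ is added to $F'$ in two situations:

- when it is added to $F$, provided $\omega_e\ge1-\lambda'_e/\lambda_e$;
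- at a point $(\tau,s)$ of $\Pi_e$ with $s\le(\lambda'_e-\lambda_e)_+$.

Its total rate is $\lambda'_e$, so $F'$ has the correct law.

For a large constant $B$, put
$$\varphi(\tau)=B\min(\beta\tau^{-B-1},\ \rho\tau^{-1/2}),\qquad\Phi(\tau)=\int_\tau^1\varphi\le\beta\tau^{-B}.$$
We *flag* $e$ at time $\tau$ if $\Pi_e$ has a point $(\tau,s)$ with $s\le p\varphi(\tau)$, or if $e\in G$, $t_e=\tau$ and $\omega_e\le\varphi(\tau)$. Given $G$, different pairs are flagged independently. By Chernoff's inequality and monotonicity in $\tau$, wvhp the number of pairs at $v$ flagged during $[\tau,1]$ is $O(pM_v\Phi(\tau)+\ell)$, for all $v$ and $\tau$. Here and in the next paragraph, implicit constants do not depend on $B$.

On these events and those of Lemma 8, we claim that $F\triangle F'$ always consists of pairs already flagged. Suppose this holds until just before time $\tau$. Then
$$|y_v-y'_v|=O\big((\beta+\Phi(\tau))/\tau\big)=O(\beta\tau^{-B-1}).$$
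Also $|y_v-y'_v|=O(\rho/\sqrt\tau)$. So, if $B$ is large enough, Lemma 8 gives
$$|\lambda_e-\lambda'_e|\le p\varphi(\tau)/3\qquad(e\notin F\cup F').$$
Since $\lambda_e\ge p/3$, such a pair can enter exactly one of $F,F'$ at time $\tau$ only if it is flagged then. The claim follows by induction over the jumps.

Complete $F'_{\tau_1}$, using the conditional law, to a graph $H\sim\mu_{D'}$ with independent uniform edge times. Wvhp:

**(H1)** Every edge of $H$ with time greater than $\tau_1$ is flagged or belongs to $G$.

**(H2)** Every unflagged edge of $G$ with time greater than $\tau_1$ belongs to $H$, with the same time.

Put $c=1/(4B+4)$. The inequality $\min(a,b)\le a^cb^{1-c}$ gives $\varphi(\tau)\le B\beta^c\rho^{1-c}\tau^{-3/4}$. Hence
$$\Phi(0)=O(\beta^c\rho^{1-c}).\tag{4}$$

### 3.3 The last edges

We have no control over the edges of $H$ with time at most $\tau_1$. The next lemma replaces them without changing the law of the graph.

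**Lemma 9.** Starting from $H$, one can construct $G'\sim\mu_{D'}$ and independent $\mathrm{Exp}(1)$ variables $E_e^+,E_e^-$. These variables are independent of everything constructed so far, and wvhp:

(i) every edge $e$ of $G'$ is an edge of $H$ with time greater than $\tau_1$, or has $E_e^+=O(p\rho^2)$;

(ii) every edge $e$ of $H$ with time greater than $10\tau_1$ belongs to $G'$, or has $E_e^-=O(\rho^2)$.

*Proof.* **Ports.** Orient $H$ from $V_1$ to $V_2$ in the bipartite case, and by independent fair coins in the complete case. Call the $n$ vertices of $V_1$ *tails*. Wvhp every tail $u$ has out-degree $d^+_u=(1+O(\rho))\bar d$, where $\bar d=d$ or $d/2$ respectively. If this fails, set $G'=H$.

Order the arcs leaving $u$ by increasing time, and attach the $i$th arc to the *port* $(u,i)$. A *configuration* assigns a head in $V_2$ to every port so that the underlying graph is simple and has degrees $D'$. Given the out-degrees, the initial configuration is uniform.

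Let $k=\lceil2\tau_1d\rceil=O(\ell)$. Initially the ports $(u,i)$ with $i\le k$ are *provisional*, and the others are *settled*. Since $C_1$ is large, wvhp all arcs with time at most $\tau_1$ are provisional, and all arcs with time greater than $10\tau_1$ are settled.

**The chain.** A tail is *active* if it has a provisional port. Its *current* port is its provisional port of largest index. Let $r$ be the number of active tails, and let $r_0$ be a large constant multiple of $\ell$. While $r>0$, perform one of the following two steps, chosen by a fair coin.

- *Swap.* Choose a uniform current port and, independently, a uniform port. Exchange their heads if the result is a configuration.
- *Settle.* Resample the heads of the current ports uniformly, given all other heads. Then choose a uniform tail $u$. If $u$ has at least two provisional ports, settle its current port. If $u$ is active and no tail has two or more provisional ports, settle its current port with probability $1$ when $r\ge r_0$, and with probability $1/r$ when $r<r_0$.

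Wvhp every tail is reduced to one provisional port within $O(n\ell)$ steps, and until then $r=n$. After $O(n\ell)$ further steps, wvhp $r<r_0$. From then on, each step settles a port with probability $1/(2n)$. So wvhp all ports are settled within some deterministic number $T=O(n\ell)$ of steps. Stop after at most $T$ steps, and let $G'$ be the underlying graph.

The sequence of step types and provisional sets does not depend on the configuration. Given this sequence, each step preserves the uniform law on configurations. Thus the configuration is uniform at every step, and $G'\sim\mu_{D'}$ exactly.

**Available swaps.** Call an arc $a\to b$ *compatible* with an arc $u\to v$ if $a\in W_v$ and $b\in W_u$ in the present graph. Exchanging their heads then gives a configuration. Wvhp the following hold at all steps.

1. Every arc is compatible with at least $1/5$ of all arcs, and so at least $1/10$ of all arcs are both compatible with it and settled.
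2. If $r\ge r_0$, every arc is compatible with at least $r/10$ current arcs.

The first statement follows from stationarity, (2), $q^2\ge1/4$, and Chernoff's inequality for the orientation. Only an $O(\rho^2)$ proportion of the ports are provisional.

For the second, condition on the oriented graph and on $r$. By symmetry, the active tails form a uniform $r$-set, and their current arcs are independent uniform out-arcs. The expected number of current arcs compatible with a given arc is at least $0.19r$. Hoeffding's bound, which also holds for sampling without replacement [6], gives failure probability $e^{-\Omega(r)}$.

Let $i_v$ be the number of current ports with head $v$. Resampling does not change $i_v$. Wvhp, at every resampling with $r\ge r_0$, all but an $n^{-10}$ proportion of the possible outcomes satisfy statement 2. Consider such an outcome in which the current port of $u$ has head $v$. We can swap this head with that of another current port in at least $r/10$ ways, and each result arises in at most $i_v$ ways. Hence, given the past,
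$$\mathbb P(\text{the current port of }u\text{ receives head }v)\le10\,i_v/r+n^{-10}.\tag{5}$$

**Load at a vertex.** Let $J_v$ be the sum of $i_v/r$ over all steps, with each term evaluated at the start of its step. We claim that wvhp
$$J_v=O(n\ell/M).\tag{6}$$
Consider the number of provisional ports with head $v$. Initially it is wvhp $O(\tau_1pM_v)=O(n\ell/M)$. It increases only in a swap whose second port has head $v$. This has probability $O(pM_v/(nd))=O(1/M)$ per step. So wvhp it increases $O(n\ell/M)$ times, and therefore also decreases $O(n\ell/M)$ times. By statement 1, each step decreases it with conditional probability at least $i_v/(20r)$. The martingale Chernoff bound now gives (6).

**Domination.** We apply Lemma 6 to the elements $(e,+)$ and $(e,-)$.

- A step which settles a port carrying the pair $e$ selects $(e,+)$.
- A swap is split into two steps. First choose the current arc $u\to v$ and the tail $w$ of the second port. This selects $(wv,+)$ if $w\ne v$. Then choose the port at $w$, with head $z$ say. This selects $(wz,-)$.

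Every pair that comes to occupy a settled port is selected with $+$, and every pair that leaves one is selected with $-$.

Each selection probability of $(uv,+)$ is $O(1/n)$. Wvhp each is also $O((i_u+i_v)/(nr)+n^{-10})$. For swaps this is immediate. For settling it follows from (5) when $r\ge r_0$, and from the extra factor $1/r$ when $r<r_0$. By (6), these probabilities sum to $O(\ell/M)=O(p\rho^2)$.

Each selection probability of $(e,-)$ is $O(1/d)$, and it vanishes unless the chosen tail $w$ is an end of $e$. Wvhp each tail is chosen $O(\ell)$ times, so the sum is $O(\ell/d)=O(\rho^2)$.

Lemma 6 now gives (i) and (ii). ∎

*Proof of Proposition 7.* Let $S$ consist of:

- all flagged pairs;
- the edges of $G$ with $t_e\le10\tau_1$ or with $E_e^-$ below the bound in Lemma 9(ii);
- the pairs outside $G$ with $E_e^+$ below the bound in Lemma 9(i).

By (H1), (H2) and Lemma 9, wvhp $G\triangle G'\subseteq S$.

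Given $G$, pairs belong to $S$ independently. By (4) and $\rho^2\le\beta$, there is $\gamma=O(\beta^c\rho^{1-c})$ such that edges of $G$ do so with probability at most $\gamma$, and other pairs with probability at most $p\gamma$. A label lies within $p\gamma$ of $p$ with probability $\gamma$ for an edge, and $p\gamma/q$ for a non-edge. So we can generate the labels, with their required law given $G$, in such a way that every pair of $S$ has its label within $p\gamma$ of $p$. ∎

## 4. Proof of Theorem 1

Now $\rho\to0$. Recall that $\eta=\sqrt{2pq\ell/M}$, so that
$$p\rho\le\eta\le\sqrt2\,p\rho,\qquad\eta M_v\ge\sqrt{pM_v\ell}\ge\ell/\rho.$$
Put $\varepsilon=10^{-4}$ and $\eta'=(1-\varepsilon/2)\eta$. Take $C,c$ from Proposition 7 with $A=L=1$, and fix $0<\delta<1/4$ with $C(2\delta)^c\le1/4$.

Let $G=G_p$ and $x_v=\deg_G(v)/M_v-p$. Call $v$ *atypical* if $|x_v|>\delta\eta$, and *extreme* if $|x_v|>(1-\varepsilon)\eta$.

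### 4.1 Degrees in the process

Fix $a>0$ and let $p'=p+O(\eta)$. Since $\eta=o(p)$, standard binomial estimates [7] show that each tail of $\mathrm{Bin}(M_v,p')$ at distance $a\eta M_v$ from the mean has probability $n^{-(a^2+o(1))M_v/M}$. (The lower bound follows from Stirling's formula.) Consequently, whp:

**(E1)** All $|x_v|\le2\eta$. There are at most $k:=n^{3\varepsilon}$ extreme vertices. Also $|e(G)/e(K)-p|\le\eta/\ell$. If $M\le n/4$, no vertex of $V_2$ is extreme.

**(E2)** At most a proportion $\theta:=n^{-\delta^2/2}$ of each class is atypical.

**(E3)** Every $v$ satisfies $\deg_{G_{p-2\eta}}(v)<pM_v<\deg_{G_{p+2\eta}}(v)$. No pair joining two extreme vertices has its label within $2\eta$ of $p$.

**(E4)** Some $v$ has $\deg_{G_{p-\eta'}}(v)>pM_v$, and some $v$ has $\deg_{G_{p+\eta'}}(v)<pM_v$.

The estimate for $e(G)$ is Chebyshev's inequality. The rest of (E1)–(E3) follows from first moments. For the last part of (E3), we may assume $M>n/4$ by (E1). Given the label of a pair, the degrees of its ends are independent. So the expected number of offending pairs is at most $\eta n^{4\varepsilon+o(1)}=o(1)$.

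In (E4), the expected numbers of suitable vertices in $V_1$ tend to infinity. In the bipartite case their degrees are independent. In $K_n$, two degrees are independent given their common pair, and shifting a threshold by one changes these tail probabilities by a factor $1+o(1)$. So the second moment method applies.

We will construct $R$ so that whp:

**(A)** At each extreme vertex $u$, the edges of $R$ are the $pM_u$ pairs at $u$ with the smallest labels.

**(B)** Every pair of $G\triangle R$ without an extreme end has its label within $\eta'$ of $p$.

This suffices. Suppose $\deg_{G_t}(v)\le pM_v$ for all $v$. Then $t<p-\eta'$ by (E4). Edges of $G_t$ with an extreme end belong to $R$ by (A), and the others by (B). The other inclusion is symmetric.

### 4.2 The exploration

First reveal $e(G)$, the set of extreme vertices, and their degrees in $G$. We maintain a set $Q$ of processed vertices, initially empty.

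To *process* a vertex $u$ whose $G$-degree is known, put $\Omega=\Gamma(u)\setminus Q$ and reveal the labels from $u$ to $\Omega$. Also choose $N_R(u)\cap\Omega$, and then add $u$ to $Q$. We call $N_G(u)\cap\Omega$ and $N_R(u)\cap\Omega$ the *$G$-row* and the *$R$-row*. The $R$-row is generated from the newly revealed labels and fresh randomness. Given the past, it will always have the law it has in a uniform completion of the $R$-rows already chosen.

There are three stages.

1. Process the extreme vertices.
2. Go through the other vertices in a fixed order, asking whether each is atypical. If it is, reveal its degree and process it before asking about the next vertex.
3. Reveal the degree sequence of $G-Q$. Couple the remaining labels with a uniform completion of $R$.

Put $\kappa=\theta^{1/3}+\rho^{1/2}=o(1)$. We give up if (E1) fails, if more than a proportion $\theta$ of a class is known to be atypical, or if the following ever fails:
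$$\big|\,|N_J(v)\cap Q|-p|\Gamma(v)\cap Q|\,\big|\le\kappa\eta M_v\qquad(v\notin Q,\ J\in\{G,R\}).\tag{7}$$
On giving up, complete $R$ uniformly using fresh randomness. Every part of $R$ is drawn from its correct conditional law, so $R$ is exactly uniform.

Given the past, $G-Q$ is uniform among the graphs on $K-Q$ that have a known number of edges and have each degree in a known interval. Given $G-Q$, the remaining labels are independent and uniform on $[0,p]$ or $(p,1]$, as appropriate.

Until we give up, every possible degree sequence of $G-Q$ is $3\rho$-regular, and that of $R-Q$ is $2\kappa\rho$-regular. By the row estimate, the next $G$-row is $O(\rho)$-balanced and the next $R$-row is $o(\rho)$-balanced. By (1), each contains a given $v\in\Omega$ with probability $p(1+O(\rho))$. So wvhp the left side of (7) is always
$$O\big(\theta p\rho M_v+\sqrt{\theta pM_v\ell}+\ell\big)=o(\kappa\eta M_v).$$
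Thus whp we never give up.

We need a much better estimate for the $G$-row. Call an unprocessed vertex *free* if its exact degree has not been revealed. Put $a=1/2$ in Stage 1 and $a=\delta/2$ in Stage 2.

**Lemma 10.** Suppose we have not given up and are about to process $u$. Let $P$ be the set of non-free vertices of $\Omega$. Given the intersection of the $G$-row with $P$, the rest of the row is $\gamma_0$-balanced in $\Omega\setminus P$, where
$$\gamma_0=\frac{n^{-a^2/100}}{\sqrt{pM_w}}\qquad(w\in\Gamma(u)).$$

*Proof.* For a row $S$, let $\mathcal G_S$ be the set of graphs on $K-Q-u$ consistent with $S$ and the past. The probability of $S$ is proportional to $|\mathcal G_S|$.

Let $S'=S-v+w$, with $v,w$ free. A graph in $\mathcal G_S$ also belongs to $\mathcal G_{S'}$, unless the degree of $v$ or of $w$ is at an end of its allowed interval. So it suffices to show that, in a uniform member of $\mathcal G_S$, a free vertex $w\in\Omega$ is at a given end with probability $o(\gamma_0)$.

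Let $m=(1-o(1))M_w$ be the degree of $w$ in $K-Q-u$. Divide all degrees in the class of $w$ by $m$, and put $b=a\eta$. By (E1) and (7), the following hold in that class, for every graph of $\mathcal G_S$:

- all normalised degrees lie within $3\eta$ of $p$;
- their average is $p+o(\eta)$;
- the allowed interval of each free vertex contains $[p-b,p+b]$.

For the average, we also use that only an $O(\theta)$ proportion of each class has been deleted. Call a vertex *low* if its normalised degree is at most $p+b/2$. The first two properties show that at least a proportion $a/7$ of the class is low. So at least a proportion $a/10$ is both free and low.

Fix a free $z\ne w$ in this class. Consider a degree sequence in which $w$ is at its upper end and $z$ is low. For each $0\le j\le bm/10$, move $j$ units of degree from $w$ to $z$. The new sequence is still allowed. Distinct choices of the original sequence and $j$ give distinct results. By Lemma 3(a), each unit moved multiplies the number of graphs by at least
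$$\frac{p+0.9b}{p+0.6b+1/m}\ge e^{b/(4p)}.$$
Therefore
$$\mathbb P(w\text{ is at its upper end and }z\text{ is low})\le\Big(\sum_{0\le j\le bm/10}e^{jb/(4p)}\Big)^{-1}=O\Big(\frac{e^{-b^2m/(80p)}}{bm}\Big).$$
This is $o(\gamma_0)$, because $b^2m/p\ge(1-o(1))a^2\ell$ and $bm\gg\sqrt{pM_w}$. Averaging over $z$ removes the condition on $z$, at the cost of the constant factor $10/a$.

For the lower end, move degree to $w$ from free vertices of normalised degree at least $p-b/2$. The calculation is the same. ∎

### 4.3 Stage 1: extreme vertices

Let $u$ be extreme and $w\in\Gamma(u)$. By (E1), $M_w\ge n/4\ge M_u/4$. We show that both rows of $u$ are nearly uniform in total variation.

**The $G$-row.** The set $P$ of Lemma 10 has at most $k$ elements, and is empty unless $M>n/4$. Apply Lemma 4(b) first to $P$, with $\gamma=O(\rho)$. Then apply it conditionally to all of $\Omega\setminus P$, with $\gamma=\gamma_0$. The distance from a uniform subset of the same size is
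$$O\big(\sqrt{k\ell/n}+\gamma_0\sqrt{pM_u}\big)=O(n^{-1/400}).$$
The label order on $\Omega$ lists the $G$-row in uniformly random order, followed by its complement in uniformly random order. So it is within the same distance of a uniform ordering.

**The $R$-row.** The remaining $R$-degrees on $\Omega$ differ by at most $k$. So the row is $O(k/(pn))$-balanced, as well as $o(\rho)$-balanced. These degrees are all equal outside the set $P'\subseteq\Omega$ of vertices with an $R$-neighbour in $Q$, and $|P'|\le kpn$. By symmetry, given its intersection with $P'$, the rest of the row is uniform. Lemma 4(b) bounds its distance from a uniform subset of the same size by
$$O\Big(\frac k{pn}\sqrt{p\cdot kpn}\Big)=O(k^{3/2}n^{-1/2}).$$

We can therefore couple the $R$-row to be an initial segment of the label order on $\Omega$, with failure probability $O(n^{-1/400})$. Since $kn^{-1/400}=o(1)$, whp this succeeds for all extreme vertices.

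Property (A) now follows by induction. Let $u'\in\Gamma(u)$ be an earlier extreme vertex. By (E3), the pair $uu'$ is among the $pM_{u'}$ smallest at $u'$ exactly when its label is below $p-2\eta$. The same criterion decides whether it is among the $pM_u$ smallest at $u$. So the earlier decisions agree with (A) at $u$, and the initial segment supplies exactly the remaining pairs.

### 4.4 Stage 2: other atypical vertices

When $u$ is processed in this stage, every vertex of $\Omega$ is free. Since $\gamma_0\le d^{-1/2}=o(\rho)$, both rows are $o(\rho)$-balanced. Couple the label order with the $R$-row by Lemma 4(c). The resulting error is $r=o(\eta M_u)$.

Let $j$ and $j'$ be the sizes of the $G$-row and the $R$-row. Since $u$ is not extreme, (7) gives
$$|j-j'|\le(1-\varepsilon+2\kappa)\eta M_u.$$
So wvhp the two rows differ only at positions within $(1-\varepsilon+o(1))\eta M_u$ of position $j$ in the label order.

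The numbers of labels from $u$ to $\Omega$ in $(p-\eta',p]$ and in $(p,p+\eta']$ have laws $\mathrm{Bin}(j,\eta'/p)$ and $\mathrm{Bin}(|\Omega|-j,\eta'/q)$. Both means are $(1-\varepsilon/2+o(1))\eta M_u\gg\ell$. So wvhp both numbers exceed $(1-3\varepsilon/4)\eta M_u$. This proves (B) for the pairs revealed in Stage 2.

### 4.5 Stage 3: the remaining graph

Every remaining vertex has $|x_v|\le\delta\eta$. By (7), the degree sequences of $G-Q$ and $R-Q$ are both $2\delta\rho$-regular. Given these sequences, both graphs are uniform.

The parameters $n,d,\rho$ of the host $K-Q$ are $1+o(1)$ times those of $K$. Moreover, $d^{-1/2}+\rho^2=o(\rho)$. So Proposition 7 applies with $\beta=2\delta\rho$. Whp every remaining pair of $G\triangle R$ has its label within
$$(1+o(1))\,C(2\delta)^cp\rho\le p\rho/2\le\eta'$$
of $p$. This completes the proof of (B), and of Theorem 1. ∎
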